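\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ai}{Ai}

\title{On dispersive properties of isotropic quasiperiodic $XY$ spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the one-particle Hamiltonians $H$ of isotropic $XY$ chains in a quasiperiodic field. For a Diophantine frequency, a typical analytic potential of arbitrary size, and every phase, we prove
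$$
\|e^{-itH}P_{\ac}\|_{\ell^1\to\ell^\infty}\le C\,2^{\log^*t}\,t^{-1/3},
$$
where $\log^*$ is the iterated logarithm. The exponent $1/3$ is optimal whenever $P_{\ac}\ne0$. This covers the almost Mathieu operator at every subcritical coupling. The same estimate holds for all reflectionless Jacobi matrices with rapidly decaying, polynomially separated gaps. We show that in this class the bound $Ct^{-1/3}$, known for periodic Schr\"odinger operators, is false.
\end{abstract}
\maketitle

\section{Introduction}
The isotropic $XY$ chain on a finite interval $\Lambda\subset\Z$ in a magnetic field $\{\nu_j\}$ has the Hamiltonian
$$
H_\Lambda=-\sum_{j,j+1\in\Lambda}\left(\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y\right)-\sum_{j\in\Lambda}\nu_j\sigma_j^z .
$$
By the Jordan--Wigner transformation (see \cite{HSS}), its dynamics is governed by the operator $(H_{\eff}\psi)_n=\psi_{n+1}+\psi_{n-1}+\nu_n\psi_n$. We are interested in quasiperiodic fields, for which $H_{\eff}$ is
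\begin{equation}\label{qp}
(H(x)\psi)_n=\psi_{n+1}+\psi_{n-1}+v(x+n\alpha)\psi_n,\qquad x\in\T^d .
\end{equation}
Here $v$ is real analytic, and $\alpha$ is \emph{Diophantine}: $\dist(\ell\cdot\alpha,\Z)\ge c|\ell|^{-\tau}$ for some $c,\tau>0$ and all $\ell\in\Z^d\setminus\{0\}$.

Absolutely continuous spectrum of $H_{\eff}$ leads to ballistic propagation. Lower bounds on the Lieb--Robinson velocity were found in \cite{DLY} for periodic fields. Kachkovskiy \cite{Ka} obtained them for a large class of quasiperiodic fields, in terms of the group velocity. Ballistic transport for \eqref{qp} was established in \cite{Zh,GK}. These results describe a wave packet on the spatial scale $t$. They give no rate at which its value at an individual site must decay. Such a rate is needed for decay of spin correlations and for nonlinear problems, and it is measured by
$$
\|e^{-itH}P_{\ac}\|_{1\to\infty}=\sup_{m,n}|(e^{-itH}P_{\ac}\delta_m,\delta_n)|,
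$$
where $P_{\ac}$ projects onto the absolutely continuous subspace.

For the free Laplacian this norm decays like $t^{-1/3}$ \cite{SK}. Periodic potentials were considered in \cite{MZ}, and Damanik, Fillman and Young \cite{DFY} proved the bound $Ct^{-1/3}$ for all of them. Limit-periodic potentials are the subject of the recent preprint \cite{BDFY}. For \eqref{qp}, the closest earlier result is due to Bambusi and Zhao \cite{BZ}. By a KAM argument, they obtained the bound $t^{-1/3}\exp(C(\log\log t)^2)$ for perturbatively small $v$. This leaves two questions. Does dispersion persist throughout the absolutely continuous regime? Is the loss with respect to $t^{-1/3}$ a defect of the method?

In this paper we answer the first question for typical analytic one-frequency potentials, with no smallness assumption. In particular, for $v(x)=2\lambda\cos2\pi x$ with any $|\lambda|<1$, we get
$$
\|e^{-itH(x)}\|_{1\to\infty}\le C\,2^{\log^*|t|}\,|t|^{-1/3},\qquad |t|\ge1,\quad x\in\T .
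$$
Here $\log^*t$ is the number of times the logarithm has to be applied to $t$ to obtain a number at most $1$. Thus the loss grows more slowly than $\log\log\cdots\log t$ with any fixed number of logarithms. The proof uses only the geometry of the spectrum and the absence of reflection. Under these hypotheses we also answer the second question: some unbounded loss is unavoidable, however fast the gaps decay.

The rate $t^{-1/3}$ comes from critical points of the group velocity, and every gap creates a new one. Most of them contribute very little. However, a gap that falls almost exactly on an existing critical point splits it in two, and this can multiply its contribution by $2^{1/3}$. Successive splittings occur on exponentially separated scales, so only $\log^*t+O(1)$ generations of them are visible at time $t$.

Two ingredients come from earlier work. The use of the sign of the third derivative of the quasimomentum is taken from the periodic case \cite{DFY}. The factorization of the Green's function in Section 4 is a local version of the one underlying the theory of Sodin and Yuditskii \cite{SY}. For concrete operators we rely on Avila's global theory \cite{Av1,Av2} and on the gap estimates of Leguil, You, Zhao and Zhou \cite{LYZZ}.

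Section 2 introduces the class of operators. Section 3 states the results and applies them to \eqref{qp}. Section 4 studies the Green's function. Sections 5 and 6 prove Theorems \ref{main} and \ref{counter}, and Section 7 returns to the spin chain.

\section{Reflectionless operators with small gaps}
Let $(J\psi)_n=p_n\psi_{n+1}+p_{n-1}\psi_{n-1}+q_n\psi_n$ be a bounded Jacobi matrix on $\ell^2(\Z)$, with $p_n>0$ and $q_n\in\R$. Let $G(m,n;z)$ be the kernel of $(J-z)^{-1}$. Let $u_\pm$ be solutions of $Ju=zu$ that are square summable at $\pm\infty$. The Weyl functions
$$
m^+_{n+1}=-\frac{u_+(n+1)}{p_nu_+(n)},\qquad m^-_n=-\frac{u_-(n)}{p_nu_-(n+1)}
$$
map the upper half-plane $\C_+$ into itself. We call $J$ \emph{reflectionless on $\Sigma$} if $p_n^2\,m_{n+1}^+\overline{m_n^-}=1$ at $E+i0$, for all $n$ and almost all $E\in\Sigma$. This implies $\re G(n,n;E+i0)=0$ almost everywhere on $\Sigma$.

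Consider a compact set $\Sigma=[E_0^-,E_0^+]\setminus\bigcup_{j\in\mathcal J}I_j$, where $E_0^-<E_0^+$. Its bounded gaps $I_j=(E_j^-,E_j^+)$, of lengths $\gamma_j$, are indexed by a subset $\mathcal J\subset\N$. Put $I_0=\R\setminus[E_0^-,E_0^+]$. We say that $\Sigma$ has \emph{small gaps} if, for some indexing and some $C_0,c_0,b>0$ and $0<a\le1$,
\begin{equation}\label{gaps}
\gamma_j\le C_0\exp(-c_0j^a),\qquad \dist(I_i,I_j)\ge c_0j^{-b}\quad(0\le i<j).
\end{equation}
Such a set is \emph{homogeneous}: $|\Sigma\cap(E-r,E+r)|\ge cr$ for $E\in\Sigma$ and $0<r\le1$. Indeed, for small $r$, at most one gap of index less than $(c_0/2r)^{1/b}$ meets this interval. It lies on one side of $E$, and the other gaps have total length $o(r)$.

We call the pair $(J,\Sigma)$ \emph{admissible} if $\Sigma$ has small gaps, $J$ is reflectionless on $\Sigma$, and one of the following holds.
\begin{enumerate}
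\item[(A)] $\Sigma=\sigma(J)$.
\item[(B)] $J=H(x)$ is given by \eqref{qp}, the set $\Sigma=\sigma(J)\cap[E_0^-,E_0^+]$ is at a positive distance from the rest of the spectrum, and the Lyapunov exponent vanishes on $\Sigma$.
\end{enumerate}

We will use the following known facts.
\begin{enumerate}
\item If $J$ is reflectionless on a homogeneous set $\Sigma$, its spectral measures are absolutely continuous on $\Sigma$ \cite{SY,PR}.
\item If also $\Sigma=\sigma(J)$, then $p_n$ and $q_n$ are the values of continuous functions on the torus $\T^{\mathcal J}$ along an orbit of the translation by $(\omega_j)_{j\in\mathcal J}$. Here $\omega_j$ is the equilibrium measure of the part of $\Sigma$ to the left of $I_j$ \cite{SY}.
\item Among uniformly bounded Jacobi matrices, being reflectionless on a fixed set is preserved by strong limits \cite{Rem}.
\item For almost every $x$, the operator $H(x)$ is reflectionless on the set where the Lyapunov exponent vanishes \cite{Si}. By (3), this holds for every $x$.
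\end{enumerate}

\section{Main results}
\begin{theorem}\label{main}
Let $(J,\Sigma)$ be admissible. Then
\begin{equation}\label{upper}
\|e^{-itJ}\one_\Sigma(J)\|_{1\to\infty}\le C\,2^{\log^*|t|}\,|t|^{-1/3},\qquad |t|\ge1 .
\end{equation}
The constant depends only on $\Sigma$ in case $(A)$, and only on $v,\alpha,\Sigma$ in case $(B)$. Moreover,
\begin{equation}\label{lower}
\limsup_{t\to+\infty}\frac{\log\|e^{-itJ}\one_\Sigma(J)\|_{1\to\infty}}{\log t}=-\frac13 .
\end{equation}
\end{theorem}

The next theorem shows that the additional factor in \eqref{upper} cannot be replaced by a constant. A gap has \emph{label} $\ell\in\Z$ if the corresponding $\omega_j$ equals $\ell\alpha$ modulo $1$.

\begin{theorem}\label{counter}
Let $\alpha\in\R$ be irrational, and let $\{\eta_\ell\}_{\ell\in\Z}$ be any positive numbers. There are continuous functions $p,q$ on $\T$ such that the Jacobi matrix $J$ with $p_n=p(n\alpha)$, $q_n=q(n\alpha)$ has the following properties. The pair $(J,\sigma(J))$ is admissible, the gap with label $\ell$ has length at most $\eta_\ell$, and
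$$
\limsup_{t\to+\infty}\,t^{1/3}\|e^{-itJ}\|_{1\to\infty}=\infty .
$$
\end{theorem}

For the spin chain, let $\langle\cdot\rangle_{\beta,\Lambda}$ be the Gibbs state at inverse temperature $\beta\in[0,\infty)$, and let $\sigma_j^z(t)=e^{itH_\Lambda}\sigma_j^ze^{-itH_\Lambda}$. Put
$$
C_\beta(j,l;t)=\lim_{\Lambda\to\Z}\left(\langle\sigma_j^z(t)\sigma_l^z\rangle_{\beta,\Lambda}-\langle\sigma_j^z\rangle_{\beta,\Lambda}\langle\sigma_l^z\rangle_{\beta,\Lambda}\right).
$$

\begin{cor}\label{xy}
If $(H_{\eff},\sigma(H_{\eff}))$ is admissible, then
$$
\sup_{j,l}|C_\beta(j,l;t)|\le C(\beta)\,4^{\log^*|t|}\,|t|^{-2/3},\qquad|t|\ge1 .
$$
For $\beta=0$ the exponent $2/3$ cannot be increased.
\end{cor}

\subsection{Concrete classes of operators}
Let $d=1$. An energy in the spectrum is \emph{supercritical} if its Lyapunov exponent is positive. It is \emph{subcritical} if the Lyapunov exponent vanishes and remains zero under small imaginary shifts of $x$. The operator is \emph{acritical} if every energy in the spectrum is of one of these types. For a fixed irrational $\alpha$, acritical potentials form an open, dense and prevalent set of analytic functions \cite{Av1}. The almost Mathieu operator with $|\lambda|<1$ is subcritical on its whole spectrum.

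\begin{cor}\label{one}
Let $d=1$, let $\alpha$ be Diophantine, and let $H(x)$ be acritical. There is $C=C(v,\alpha)$ such that
\begin{equation}\label{qpbound}
\|e^{-itH(x)}P_{\ac}\|_{1\to\infty}\le C\,2^{\log^*|t|}\,|t|^{-1/3},\qquad |t|\ge1,\quad x\in\T .
\end{equation}
If $P_{\ac}\ne0$, the exponent $1/3$ cannot be increased for any $x$.
\end{cor}
\begin{proof}
By \cite{Av1}, the subcritical spectrum is a finite union of sets $\Sigma=\sigma(H)\cap[E_0^-,E_0^+]$, each separated from the rest of the spectrum. Two estimates are known for such a set (see \cite{LYZZ}, which builds on \cite{AJ,Av2}). The integrated density of states is $\frac12$-H\"older continuous on $[E_0^-,E_0^+]$. Also, a gap in this interval on which it equals $\ell\alpha$ modulo $1$ has length at most $Ce^{-c|\ell|}$.

Every gap has such a label \cite{DS}. By H\"older continuity and the Diophantine condition, gaps with labels $\ell\ne\ell'$ are at distance at least $c|\ell-\ell'|^{-2\tau}$. This includes the two gaps adjacent to $\Sigma$. Indexing the gaps by increasing $|\ell|$ gives \eqref{gaps}. By fact (4), $(H(x),\Sigma)$ is admissible for all $x$.

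The spectrum is purely absolutely continuous on each $\Sigma$ by fact (1). The supercritical part carries no absolutely continuous spectrum for any $x$ \cite{LS}. Hence $P_{\ac}$ is the sum of the projections $\one_\Sigma(H(x))$, and \eqref{upper} gives \eqref{qpbound}. Each of these projections is bounded on $\ell^1$ by the Combes--Thomas estimate, so \eqref{lower} gives the last claim.
\end{proof}

\begin{cor}\label{multi}
Let $d\ge1$, let $\alpha$ be Diophantine, and let $v$ be analytic. For all sufficiently small $|\lambda|$, the operator with potential $\lambda v$ has $P_{\ac}=I$ and satisfies \eqref{qpbound} for all $x\in\T^d$, with the optimal exponent.
\end{cor}
\begin{proof}
In this regime the Lyapunov exponent vanishes on the spectrum, and the integrated density of states is $\frac12$-H\"older \cite{HA}. The gap with label $\ell\in\Z^d$ has length at most $Ce^{-c|\ell|}$ \cite{LYZZ}. The previous argument gives \eqref{gaps} with $a=1/d$.
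\end{proof}

\begin{remark}
By \cite{KT}, estimate \eqref{qpbound} implies the Strichartz estimates $\|e^{-itH}P_{\ac}\psi\|_{L^s(\R;\ell^r)}\le C\|\psi\|_2$ whenever $3/s+1/r<1/2$.
\end{remark}
\begin{remark}
Theorem \ref{counter} concerns Jacobi matrices, and we only prove that $p,q$ are continuous. We do not know whether the bound $Ct^{-1/3}$ fails for some operator in Corollary \ref{one}, and we do not claim that the base $2$ in \eqref{upper} is optimal.
\end{remark}

\section{Properties of the Green's function}
In Sections 4 and 5, $(J,\Sigma)$ is admissible. We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ if also $Y\lesssim X$. Constants have the dependence stated in Theorem \ref{main}. Put $d(z)=\dist(z,\Sigma)$.

In case (A), let $L$ be the potential-theoretic Green's function of $\widehat\C\setminus\Sigma$ with pole at infinity. In case (B), let $L$ be the Lyapunov exponent. In both cases $L(z)=\int\log|z-E|\,d\mathcal N(E)+\mathrm{const}$, where $\mathcal N$ is a probability measure on $\sigma(J)$. Moreover, $L\ge0$, $L=0$ on $\Sigma$, and $L>0$ off $\sigma(J)$. With $d\nu=\pi^{-1}L(x)\,dx$, define the quasimomentum
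\begin{equation}\label{kdef}
k(z)=\int_{I_0}\left(\frac1{x-z}-\frac{x}{1+x^2}\right)d\nu(x)+\sum_{j\ge1}\int_{I_j}\frac{d\nu(x)}{x-z}.
\end{equation}
In $\C_+$ we have $\im k=L$, and $\re k$ is bounded. The aim of this section is to show that $G(0,n;z)e^{-ink(z)}$ is controlled uniformly in $n$.

Let $g(z,\lambda)$ be the potential-theoretic Green's function of $\widehat\C\setminus\Sigma$. Since $\Sigma$ is homogeneous, it is uniformly perfect \cite{Po}: a Brownian path crossing a small dyadic annulus centered on $\Sigma$ hits $\Sigma$ with probability at least $c$. This gives the following standard bounds. There is $\sigma>0$ such that, for $z,\lambda$ in a fixed bounded set and $\delta=\min\{d(z),d(\lambda)\}$,
\begin{equation}\label{gbound}
g(z,\lambda)\le\begin{cases}C(\delta/|z-\lambda|)^\sigma,&|z-\lambda|\ge\delta/2,\\ C+\log(\delta/|z-\lambda|),&|z-\lambda|<\delta/2.\end{cases}
\end{equation}

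\begin{lemma}\label{gsum}
Let $Z$ be a collection of points in a fixed bounded part of $\R\setminus\Sigma$, with at most two in each component of $\R\setminus\Sigma$. For $z$ in a fixed bounded set,
$$
\sum_{\lambda\in Z}g(z,\lambda)\le C+\Gamma(z),\qquad\text{where}\quad\Gamma(z)=\sum_{\lambda\in Z}\log^+\frac{d(z)}{|z-\lambda|}.
$$
At most two terms of $\Gamma(z)$ are non-zero.
\end{lemma}
\begin{proof}
The last claim holds because the disk $\{|\lambda-z|<d(z)\}$ misses $\Sigma$. Let $d=d(z)$. Choose $j_0\asymp\log(2+1/d)^{1/a}$ so that $\gamma_j\le dj^{-2/\sigma}/2$ for $j>j_0$. If $\lambda\in I_j$ with $j>j_0$, then $|z-\lambda|\ge d/2$, so $g(z,\lambda)\lesssim(\gamma_j/d)^\sigma\lesssim j^{-2}$.

All gaps with $j\le j_0$, except possibly one, are at distance $\gtrsim j_0^{-b}$ from $z$. For small $d$ they contribute $\lesssim j_0(dj_0^b)^\sigma\lesssim1$, and the exceptional gap contributes at most $C+\Gamma(z)$. If $d$ is not small, then $j_0\lesssim1$ and \eqref{gbound} applies to each term.
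\end{proof}

Fix $r$ so large that $(-r+1,r-1)$ contains $\sigma(J)$. We will use the exponential representation
\begin{equation}\label{exprep}
G(n,n;z)=-\frac1{\sqrt{z^2-r^2}}\exp\int_{-r}^r\frac{\xi_n(x)-1/2}{x-z}\,dx,
\end{equation}
where $\xi_n(x)=\pi^{-1}\arg G(n,n;x+i0)\in[0,1]$. We have $\xi_n=1/2$ almost everywhere on $\Sigma$. On each gap of $\sigma(J)$, the function $G(n,n;\cdot)$ is real with positive derivative. Hence it has at most one zero there, and this zero is simple.

Fix $n\ge0$ and put
\begin{equation}\label{Fdef}
F=\frac{G(0,n)^2}{G(0,0)G(n,n)}=\frac{u_-(0)\,u_+(n)}{u_+(0)\,u_-(n)}=\prod_{i=0}^{n-1}p_i^2m_{i+1}^+m_i^-,\qquad h=\log|F|+2nL .
\end{equation}
Since $J$ is reflectionless, the boundary values of $h$ vanish almost everywhere on $\Sigma$.

We choose a disk $U$ with real center such that $\sigma(J)\cap\overline U=\Sigma\subset U$ and $\partial U$ is at distance $\gtrsim1$ from the zeros of $G(0,0)G(n,n)$. In case (A), any fixed large disk will do. In case (B), fix three points in each of the two gaps adjacent to $\Sigma$. In each gap one of them is far from the zeros, and we let the two chosen points span a diameter of $U$. Thus $U$ belongs to a fixed finite family. Enlarging $r$, we assume $U\cap\R\subset(-r,r)$. Let $Z$ be the zeros of $G(0,0)G(n,n)$ in $U\setminus\Sigma$, with multiplicity.

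\begin{lemma}\label{hbound}
We have $|h|\le C+\Gamma$ in $\overline U\setminus\Sigma$, with $C$ independent of $n$.
\end{lemma}
\begin{proof}
At a zero of $G(j,j)$, exactly one of $u_\pm(j)$ has a simple zero. By \eqref{Fdef},
$$
h=\sum_{\lambda\in Z}\pm g(\cdot,\lambda)+h_0,
$$
where $h_0$ is harmonic in $U\setminus\Sigma$ and symmetric under conjugation. By Lemma \ref{gsum}, it suffices to show $|h_0|\lesssim1$. The function $h_0$ has non-tangential limit zero almost everywhere on $\Sigma$. For the series this follows from \eqref{gbound}, since $\sum_j(\gamma_j/\dist(E,I_j))^\sigma<\infty$ for almost every $E\in\Sigma$.

\emph{Step 1: $h_0$ is bounded, with a bound that may depend on $n$.} By \eqref{Fdef}, $h$ has a bounded harmonic conjugate in $\C_+$. So it is the Poisson integral $P[h]$ of a function in BMO, and $P[|h-h(w)|](w)\le C_n$ for $w\in\C_+$; see \cite[Chapter VI]{Ga}. If $d(w)\lesssim\im w\lesssim1$, then homogeneity shows that $\Sigma$ has harmonic measure $\gtrsim1$ from $w$. As $h=0$ on $\Sigma$, we get $P[|h|](w)\lesssim C_n$ at such points.

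For $z$ near $\Sigma$, the mean of $|h|$ over the disk of radius $d(z)/2$ centered at $z$ is $\lesssim P[|h|](\re z+2id(z))\lesssim C_n$. The mean of $\Gamma$ over this disk is $\lesssim1$. The mean value property now bounds $h_0(z)$.

\emph{Step 2: the maximum principle holds.} Let $M=\sup|h_0|$. Take $z$ near $\Sigma$. At least a third of the circle $|w-z|=d(z)/2$ consists of points with $|\im w|\ge d(z)/4$. From such a point, $\Sigma$ has harmonic measure at least $c$ in the corresponding half of $U$, so $|h_0(w)|\le(1-c)M$. Therefore $|h_0(z)|\le(1-c/3)M$ near $\Sigma$. It follows that $M=\max_{\partial U}|h_0|$.

In case (A), $|F(z)|$ is comparable to $|z|^{-2n}$ at infinity, so $h_0$ is harmonic in all of $\widehat\C\setminus\Sigma$. The same argument on the sphere gives $h_0=0$.

\emph{Step 3: the boundary values in case $(B)$.} The finitely many circles $\partial U$ form a compact subset of the resolvent set. There the Schr\"odinger cocycle is uniformly hyperbolic. Its invariant directions are uniformly transversal and analytic in $x$, with uniform bounds on their derivatives.

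Let $y_\pm(j)$ be the norm of $(u_\pm(j),u_\pm(j-1))$. Then $\log(y_\pm(n)/y_\pm(0))$ is a Birkhoff sum of a smooth function with mean $\mp L(z)$. Since $\alpha$ is Diophantine, the cohomological equation has a bounded solution, and this sum equals $\mp nL(z)+O(1)$. By transversality,
$$
|G(j,j;z)|\asymp\frac{|u_+(j)|}{y_+(j)}\cdot\frac{|u_-(j)|}{y_-(j)} .
$$
For $j=0,n$ and $z\in\partial U$, the left side is $\asymp1$ by \eqref{exprep} and the choice of $U$. Both factors on the right are at most $1$, so both are $\asymp1$. Hence $|F|\asymp e^{-2nL}$ on $\partial U$, that is, $|h|\lesssim1$ there. Also $\Gamma\lesssim1$ on $\partial U$, so $M\lesssim1$.
\end{proof}

\begin{prop}\label{rep}
For almost every $E\in\Sigma$,
$$
G(0,n;E+i0)=A(E)e^{ink(E)},\qquad A(E)=B(E)\exp\int_{(-r,r)\setminus\Sigma}\frac{f(x)}{x-E}\,dx .
$$
The functions $B$ and $f$ depend on $n$, but the following bounds do not. On $[E_0^-,E_0^+]$ we have $|B|\asymp1$ and $|B'|\lesssim1$. Furthermore, $|\re f|\le1/2$, and
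\begin{equation}\label{fmean}
\int_Y|f|\lesssim|Y|\quad\text{for every interval }Y\subset(-r,r)\setminus\Sigma\text{ with an endpoint in }\Sigma .
\end{equation}
\end{prop}
\begin{proof}
Let $R=Fe^{-2ink}$, so that $\log|R|=h$ in $\C_+$. Write
$$
\log R(z)=\frac1{\pi i}\int_{U\cap\R}\frac{h(x)}{x-z}\,dx+R_1(z).
$$
Then $\re R_1=h-P[h\one_{U\cap\R}]$ vanishes on $U\cap\R$. By Lemma \ref{hbound}, it is $O(1)$ on $\partial U\cap\C_+$. The maximum principle and reflection show that, on $[E_0^-,E_0^+]$, the function $R_1$ is purely imaginary and $|R_1'|\lesssim1$.

Now $G(0,n)=(G(0,0)G(n,n)R)^{1/2}e^{ink}$ for a suitable branch. Together with \eqref{exprep}, this gives the formula with
$$
f=\tfrac12(\xi_0+\xi_n-1)+\frac{h\one_U}{2\pi i}.
$$
On $Y$ we have $d(x)\le|Y|$, so $\int_Y\Gamma\lesssim|Y|$. This proves \eqref{fmean}.
\end{proof}

We also need lower bounds on $L$. The function $\re\sqrt{(z-E_j^-)(E_j^+-z)}$ is harmonic off the two rays $\R\setminus I_j$ and vanishes on them. In $U$ minus these rays, $L$ is harmonic and non-negative, and $L\gtrsim1$ on $\partial U$. The maximum principle, applied in the same way at the outer edges, gives
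\begin{equation}\label{Llower}
L(x)\gtrsim\sqrt{(x-E_j^-)(E_j^+-x)}\ \text{ on }I_j\ (j\ge1),\qquad L(x)\gtrsim d(x)^{1/2}\ \text{ on }I_0\cap U.
\end{equation}

\section{Proof of Theorem \ref{main}}
By fact (1) and Proposition \ref{rep},
\begin{equation}\label{kernel}
(e^{-itJ}\one_\Sigma(J)\delta_0,\delta_n)=\frac1{2\pi i}\int_\Sigma\left(Ae^{ink}-\overline Ae^{-ink}\right)e^{-itE}\,dE .
\end{equation}
We first remove the gaps that are too small to be seen at time $t$.

Let $d_j(E)=\dist(E,I_j)$. For $0\le N\le\infty$, let $\Sigma_N=[E_0^-,E_0^+]\setminus\bigcup_{1\le j\le N}I_j$. For finite $N$ we call its components \emph{bands}. Define $k_N$ and $A_N$ on $\Sigma_N$ by omitting the integrals over $I_j$, $j>N$, from \eqref{kdef} and Proposition \ref{rep}. Put $D_N=k_N'$, so that
\begin{equation}\label{Dder}
D_N^{(p)}(E)=(p+1)!\int_{\R\setminus\Sigma_N}\frac{d\nu(x)}{(x-E)^{p+2}},\qquad p\ge0 .
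\end{equation}
Thus $D_N$ and $D_N''$ are positive and convex on each band. The quantity $1/D_\infty$ is the group velocity. Since $|\re f|\le1/2$,
$$
\rho_N^{-1}\lesssim|A_N|\lesssim\rho_N,\qquad\text{where}\quad\rho_N=d_0^{-1/2}\prod_{1\le j\le N}(1+\gamma_j/d_j)^{1/2}.
$$
We will often use the following consequence of \eqref{gaps}:
\begin{equation}\label{logsum}
\sum_j\log(1+X\gamma_j^{1/2})\lesssim\log(2+X)^{1+1/a},\qquad X>0 .
\end{equation}

\begin{lemma}\label{amp}
The following bounds hold uniformly in $N$ and $n$.
\begin{enumerate}
\item[(i)] $\int_Y\rho_N\lesssim|Y|^{1/2}$ for measurable $Y\subset\Sigma_N$.
\item[(ii)] $D_N''\gtrsim1$.
\item[(iii)] If $N<\infty$ and $D_N''\le K$ on a subinterval $S$ of a band, then
$$
\sup_SD_N\lesssim K^{1/3},\qquad\sup_S|A_N|+\Var_SA_N\lesssim K^{0.21}.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
Call $j\in[1,N]$ \emph{resonant} for $E$ if $d_j\le c_1\gamma_j^{3/4}$. Here $c_1$ is so small that $c_1\gamma_j^{3/4}\le c_0j^{-b}/2$ for all $j$. Almost every $E$ has finitely many resonant indices. Non-resonant indices have $\gamma_j/d_j\lesssim\gamma_j^{1/4}$, so together they contribute a bounded factor to $\rho_N$. If there are no resonances, then $\rho_N\lesssim d_0^{-1/2}$.

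Otherwise, let $j$ be the largest resonant index. Then $d_i\ge c_0j^{-b}/2$ for $0\le i<j$. By \eqref{logsum}, these indices contribute at most $\exp(C\log(2+j)^{1+1/a})$, which is $\lesssim\gamma_j^{-1/10}$. Hence
\begin{equation}\label{res}
\rho_N\lesssim\gamma_j^{-1/10}(1+\gamma_j/d_j)^{1/2}\lesssim\gamma_j^{1/4}d_j^{-1/2}.
\end{equation}
In all cases $\rho_N\lesssim d_0^{-1/2}+\sum_{1\le j\le N}\gamma_j^{1/4}d_j^{-1/2}$, which gives (i).

From \eqref{Llower} and \eqref{Dder} we obtain, for $1\le j\le N$,
\begin{equation}\label{Dlower}
D_N''\gtrsim d_0^{-5/2},\qquad D_N''\gtrsim\begin{cases}\gamma_j^{1/2}d_j^{-5/2},&d_j\le\gamma_j,\\ \gamma_j^2d_j^{-4},&d_j\ge\gamma_j.\end{cases}
\end{equation}
The first inequality gives (ii).

For (iii), split the integral for $D_N$ at $|x-E|=s\le1$. This gives $D_N\lesssim s^2K+1/s$, and we take $s\asymp K^{-1/3}$.

Next we show that $\rho_N\lesssim K^{1/5}$ on $S$. Without resonances this is the first inequality in \eqref{Dlower}. Otherwise we use the first bound in \eqref{res}. If $d_j\le\gamma_j$, then $(\gamma_j/d_j)^{1/2}\lesssim\gamma_j^{2/5}K^{1/5}$. If $\gamma_j<d_j\le c_1\gamma_j^{3/4}$, then $K\gtrsim\gamma_j^{-1}$. The claim follows in both cases.

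Finally, \eqref{Dlower} gives $d_0\gtrsim K^{-2/5}$ and $\gamma_j/d_j\lesssim K\gamma_j^{1/2}$ on $S$. Using \eqref{fmean} and integration by parts on each gap, and then \eqref{logsum}, we get
\begin{align*}
\Var_S\log A_N&\lesssim1+\int_{(-r,r)\setminus\Sigma_N}\frac{|f(x)|\,dx}{\dist(x,S)}\\
&\lesssim\log(2+K)+\sum_{1\le j\le N}\log\left(1+\frac{\gamma_j}{\dist(I_j,S)}\right)\lesssim\log(2+K)^{1+1/a}.
\end{align*}
Together with $|A_N|\lesssim K^{1/5}$, this proves (iii).
\end{proof}

Put $\varepsilon_N=\sum_{j>N}\gamma_j^{1/4}\lesssim\exp(-cN^a)$ and $\mathcal B_N=\bigcup_{j>N}\{d_j<\gamma_j^{1/4}\}$. Then $|\mathcal B_N|\lesssim\varepsilon_N$ and $\Sigma\setminus\mathcal B_N=\Sigma_N\setminus\mathcal B_N$. On this last set, \eqref{fmean} and the local boundedness of $L$ give
\begin{equation}\label{tails}
|A/A_N-1|+|k-k_N|+|D_\infty-D_N|\lesssim\varepsilon_N .
\end{equation}
Combining this with Lemma \ref{amp}(i), for any function $|\chi|\le1$ we have
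\begin{equation}\label{trunc}
\left|\int_\Sigma\chi Ae^{i(nk-tE)}dE-\int_{\Sigma_N}\chi A_Ne^{i(nk_N-tE)}dE\right|\lesssim(1+n)\varepsilon_N^{1/2}.
\end{equation}

There can be $N+1$ bands, and $D_N$ has a critical point in each of them. The next lemma shows that very few of these points have a moderate value of $D_N''$.

\begin{lemma}\label{count}
Let $N\le C(\log t)^{1/a}$, with $t$ sufficiently large, and let $K\gtrsim1$. The set
$$
\mathcal P_K=\{E\in\Sigma_N\colon D_N''(E)\le K,\ |D_N'(E)|\le t^{-1/4}\}
$$
meets at most $C\log(2+K)^{1/a}\,2^{\log^*N}$ bands.
\end{lemma}
\begin{proof}
For $j\le N$, let $n_j$ be the number of components of $\Sigma_j$ that meet $\mathcal P_K$. Let $M_j=\nu(\bigcup_{i>j}I_i)\lesssim\exp(-cj^a)$. By \eqref{Dder} and H\"older's inequality,
$$
|D_N'-D_j'|\lesssim M_j^{1/4}K^{3/4}\qquad\text{on }\mathcal P_K .
$$
On a component of $\Sigma_j$ we have $D_j''\gtrsim1$. Hence the points of $\mathcal P_K$ in this component lie in an interval of length $\lesssim t^{-1/4}+M_j^{1/4}K^{3/4}$.

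Let $j_0=\lceil C\log(2+K)^{1/a}\rceil$ with $C$ large, and suppose $j\ge j_0$. Then $M_j^{1/4}K^{3/4}\le\exp(-c_2j^a)$. Put
$$
j'=\min\{N,\lfloor\exp(c_2j^a/2b)\rfloor\}.
$$
Since $t^{-1/4}N^b\to0$, the interval above is shorter than $c_0(j')^{-b}$. By \eqref{gaps}, it contains at most one gap with index in $(j,j']$. Therefore $n_{j'}\le2n_j$.

If $j_0\ge N$ there is nothing to prove. Otherwise $n_{j_0}\le j_0+1$. The map $j\mapsto j'$ at least exponentiates $j^{a/2}$ until it reaches $N$, so it reaches $N$ in at most $\log^*N+1$ steps.
\end{proof}

\noindent{\bf Proof of \eqref{upper}.} All bounds above are invariant under shifts of $J$, so it suffices to estimate \eqref{kernel} for $n\ge0$ and large $|t|$. Integrating $e^{-itz}G(0,n;z)$ over $\partial U$ and using the Combes--Thomas estimate, we bound \eqref{kernel} by $Ce^{C|t|-cn}$. So we may assume $n\lesssim|t|$.

Choose $N\asymp(\log|t|)^{1/a}$ with $\varepsilon_N\le|t|^{-4}$. By \eqref{trunc}, it suffices to bound
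$$
\int_{\Sigma_N}A_Ne^{i\Phi}\,dE,\qquad\Phi=nk_N-tE,
$$
for both signs of $t$. We have $\Phi'=nD_N-t$, $\Phi''=nD_N'$ and $\Phi'''=nD_N''$.

At distance $s$ from the ends of a band, $D_N''\lesssim s^{-3}$. Hence the set $\{D_N''>|t|^3\}$ has measure $\lesssim N/|t|$. By Lemma \ref{amp}(i), it contributes $\lesssim(N/|t|)^{1/2}$.

Divide the rest into \emph{shells}, the components of the sets $\{K/2<D_N''\le K\}$ with dyadic $K$, $1\lesssim K\lesssim|t|^3$. By convexity, each band contains at most two shells for each $K$. In total there are $\lesssim N\log|t|$ shells. On each shell $S$ we apply van der Corput's lemma with an amplitude of bounded variation \cite[Chapter VIII]{St}, using Lemma \ref{amp}(iii).

Suppose first that $t<0$, or that $nD_N\le t/2$ on $S$. Then $|\Phi'|\ge|t|/2$, and $\Phi'$ has at most two intervals of monotonicity. The contribution of $S$ is $\lesssim K^{0.21}/|t|\lesssim|t|^{-0.37}$.

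In the remaining case, $t>0$ and $n\gtrsim tK^{-1/3}$. The third derivative test bounds the contribution of $S$ by
\begin{equation}\label{third}
CK^{0.21}(nK)^{-1/3}\lesssim t^{-1/3}K^{0.21-2/9}\lesssim t^{-1/3}K^{-1/100}.
\end{equation}
If $K>t^{1/20}$, this is $\lesssim t^{-1/3-1/2000}$. If $K\le t^{1/20}$ and $|D_N'|>t^{-1/4}$ on $S$, the second derivative test gives instead
$$
CK^{0.21}(nt^{-1/4})^{-1/2}\lesssim t^{-0.35}.
$$
The shells considered so far contribute $o(|t|^{-1/3})$ in total. Every other shell meets $\mathcal P_K$. By \eqref{third} and Lemma \ref{count}, these shells contribute at most
$$
Ct^{-1/3}\,2^{\log^*N}\sum_{K\text{ dyadic}}K^{-1/100}\log(2+K)^{1/a}\lesssim2^{\log^*t}\,t^{-1/3}.\qed
$$

\noindent{\bf Proof of \eqref{lower}.} We test the evolution near an energy of maximal group velocity. The function $D_\infty$, given by \eqref{Dder}, is lower semicontinuous on $\Sigma$ and finite almost everywhere. Let $E_*$ be a point where it is minimal. By \eqref{Llower}, $E_*$ is not a gap edge.

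There are arbitrarily large $N$ such that
\begin{equation}\label{clean}
d_i(E_*)\gtrsim N^{-b}\qquad(0\le i\le N).
\end{equation}
Indeed, if $d_j(E_*)\le c_0j^{-b}/2$ for infinitely many $j$, take $N=j-1$ and use \eqref{gaps}. Otherwise every large $N$ works.

Fix such an $N$, and let $\delta=\exp(-c_3N^a)$, with $c_3$ so small that $\varepsilon_N\lesssim\delta^{10}$. Fix a small $\eta>0$. On $Y=[E_*-\delta,E_*+\delta]\subset\Sigma_N$, estimates \eqref{clean} and \eqref{logsum} give, for large $N$,
$$
D_N''\lesssim N^{3b},\qquad|(\log A_N)'|\lesssim N^{2b},\qquad|A_N|\ge\delta^\eta .
$$
Choose $E_\pm\in\Sigma\setminus\mathcal B_N$ with $\delta/2\le\pm(E_\pm-E_*)\le\delta$. By \eqref{tails} and minimality,
$$
D_N(E_\pm)\ge D_\infty(E_*)-C\varepsilon_N\ge D_N(E_*)-C\varepsilon_N .
$$
Taylor's formula then gives $|D_N'(E_*)|\lesssim N^{3b}\delta$.

Let $n=\lfloor\delta^{-3+\eta}\rfloor$ and $t=nD_N(E_*)\asymp n$. Then $\Phi'(E_*)=0$, and the oscillation of $\Phi$ on $Y$ is $\lesssim nN^{3b}\delta^3=o(1)$. Let $\chi(E)=\chi_0((E-E_*)/\delta)$, where $0\le\chi_0\le1$ is a non-zero smooth function supported in $[-1,1]$. Insert $\chi$ in \eqref{kernel} and use \eqref{trunc}. The first term has modulus $\gtrsim\delta|A_N(E_*)|$. The second is non-stationary and is $O(|A_N(E_*)|/t)$. The truncation error is $O(\delta^2)$. Thus
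$$
|(e^{-itJ}\chi(J)\delta_0,\delta_n)|\gtrsim\delta^{1+\eta}.
$$
On the other hand, $e^{-itJ}\chi(J)=\int\widehat\chi(s)e^{-i(t+s)J}\one_\Sigma(J)\,ds$ with $\|\widehat\chi\|_1\lesssim1$, and the range $|s|>t/2$ contributes $O(\delta^2)$. Hence $\|e^{-isJ}\one_\Sigma(J)\|_{1\to\infty}\gtrsim\delta^{1+\eta}$ for some $s\asymp\delta^{-3+\eta}$. Since $\eta$ is arbitrary, this and \eqref{upper} prove \eqref{lower}.\qed

\section{Proof of Theorem \ref{counter}}
We construct finite-gap operators whose group velocity has $2^m$ local maxima of equal height, and pass to the limit.

A \emph{comb} is a domain
$$
\{0<\re k<\pi,\ \im k>0\}\setminus\bigcup_{j=1}^Q[\kappa_j,\kappa_j+is_j],
$$
with distinct positions $\kappa_j\in(0,\pi)$ and heights $s_j>0$. Let $E(k)$ be its conformal map onto $\C_+$, normalized by $E(k)=-e^{-ik}+O(e^{-\im k})$ as $\im k\to\infty$. It is classical that $E$ maps the base of the comb onto a finite-gap set $\Sigma$, and that its inverse is the quasimomentum of $\Sigma$. The $j$-th slit is mapped onto a gap with $\omega_j=\kappa_j/\pi$, and its tip onto the critical point $c_j$ of $L$. We only use positions in the dense set $\Omega=\pi((\Z\alpha+\Z)\cap(0,1))$.

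Let $w(k)=E'(k)=1/D_\infty$ be the group velocity. By \eqref{Dder}, each critical point of $w$ inside a band is a non-degenerate maximum, and every band contains one.

We need two standard variational formulas; see \cite[Sections 3.4 and 4.1]{La}. First, $E(k)$ depends smoothly on the heights and satisfies Loewner's equation $\partial E/\partial s_j=\beta_j/(E-c_j)$ with $\beta_j>0$. Hence
\begin{equation}\label{loewner}
\frac{\partial\log w}{\partial s_j}=-\frac{\beta_j}{(E-c_j)^2}.
\end{equation}
Second, adding a slit of small height $s$ at a new position $\kappa$ replaces $E$ by $\varphi\circ E$. Here $\varphi$ removes a small arc orthogonal to $\R$, and
$$
\varphi(z)=z+\frac{\mu}{z-E(\kappa)}+O\left(\frac{s\mu}{|z-E(\kappa)|^2}\right),\qquad\mu=(1+o(1))\frac{w(\kappa)^2s^2}2 .
$$
Therefore $\log w(k)$ changes by
\begin{equation}\label{newslit}
-(1+o(1))\frac{s^2}{2(k-\kappa)^2}\qquad\text{for }s\ll|k-\kappa|\ll1,
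\end{equation}
and by $O(s^2)$ at a fixed distance from $\kappa$. These estimates hold for complex $k$, so they can be differentiated.

A \emph{configuration of order $P$} is a comb with $Q\ge3P$ slits, together with $P$ distinct critical points $k_1,\dots,k_P$ of $w$ at which $w$ takes a common value $V$. Its \emph{weight} is
$$
W=\sum_{i=1}^P|w''(k_i)|^{-1/3}.
$$
Every comb with three slits gives a configuration of order $1$.

\begin{lemma}\label{split}
A configuration of order $P$ and weight $W$ can be turned into one of order $2P$ and weight at least $\frac54W$, by changing the heights arbitrarily little and adding finitely many slits. Each new height can be taken arbitrarily small after its position has been fixed.
\end{lemma}
\begin{proof}
Consider the map
$$
\Psi\colon(s_1,\dots,s_Q)\mapsto\bigl(\log w(k_i),\ (\log w)'(k_i)\bigr)_{i=1}^P .
$$
It is a submersion. Otherwise, by \eqref{loewner}, a non-zero rational function of the form
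$$
c\mapsto\sum_{i=1}^P\left(\frac{x_i}{(E(k_i)-c)^2}+\frac{y_i}{(E(k_i)-c)^3}\right)
$$
would vanish at $c_1,\dots,c_Q$. This is impossible, since its numerator has degree less than $3P$.

Consequently, after any sufficiently small perturbation, a small change of the heights restores the equations $w(k_i)=V$, $w'(k_i)=0$. We use this twice. First, we move the points $k_i$ to nearby points of $\Omega$. Then we add very short slits elsewhere, so that $Q\ge6P$. The weight changes as little as we wish.

Now let $\theta_i=-\frac12(\log w)''(k_i)>0$, and let $\varepsilon$ be small. For $(x_i,y_i)_{i\le P}$ in a bounded set, adjust the heights by $O(\varepsilon)$, continuously in these parameters, so that
$$
\log w(k_i)=\log V+\varepsilon^2x_i,\qquad(\log w)'(k_i)=\varepsilon y_i .
$$
Then add a slit of height $\varepsilon^2\sqrt{2/\theta_i}$ at each $k_i$. By \eqref{newslit}, the new velocity $\widetilde w$ satisfies
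$$
\varepsilon^{-2}\log\frac{\widetilde w(k_i+\varepsilon u)}V\longrightarrow x_i+y_iu-\theta_iu^2-\frac1{\theta_iu^2}\qquad(\varepsilon\to0).
$$
The convergence is in $C^2$, locally uniformly in $u\ne0$ and in the parameters.

For $x_i=y_i=0$, the limit has two maxima, at $u=\pm\theta_i^{-1/2}$. Both have value $-2$ and second derivative $-8\theta_i$. The derivatives of the two maximal values with respect to $(x_i,y_i)$ are $(1,\pm\theta_i^{-1/2})$, which are linearly independent. By Brouwer degree, for small $\varepsilon$ there are parameters $x_i,y_i=o(1)$ for which all $2P$ maxima of $\widetilde w$ equal $Ve^{-2\varepsilon^2}$.

Each maximum has been replaced by two, and the second derivative has been multiplied by $4+o(1)$. So the weight is multiplied by $2\cdot4^{-1/3}+o(1)$, and $2^{1/3}>5/4$.
\end{proof}

To a comb we associate the reflectionless finite-gap matrix $J$ with spectrum $\Sigma$ for which $G(0,0;z)=\int(E-z)^{-1}d\mathcal N(E)$, where $\mathcal N$ is the equilibrium measure. The zeros of this function are the points $c_j$, and we assign all the corresponding poles to $m_1^+$; see \cite[Chapter 8]{Te}. The Weyl functions of $J$, and hence each of its coefficients, depend continuously on the heights. This remains true as a slit shrinks to a point, since the residue at the corresponding pole then tends to zero.

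\begin{lemma}\label{airy}
For a configuration of weight $W$,
$$
\limsup_{t\to+\infty}t^{1/3}\|e^{-itJ}\|_{1\to\infty}\ge2^{1/3}\Ai(0)\,W .
$$
\end{lemma}
\begin{proof}
On $\Sigma$ we have $G(0,0;E+i0)=i/w$. Changing variables in \eqref{kernel},
$$
(e^{-itJ}\delta_0,\delta_n)=\frac1{2\pi}\int_0^\pi\left(b_ne^{ink}+\overline{b_n}e^{-ink}\right)e^{-itE(k)}\,dk,\qquad b_n=\frac{u_+(n)}{u_+(0)}e^{-ink}.
$$
The zeros of $G(0,0)$ lie in open gaps. So the theta function formula for $u_+$ \cite[Chapter 9]{Te} shows that $n\mapsto b_n$ is an almost periodic sequence of $C^1$ functions of $k$ on the closed bands. Also $b_0=1$.

Enlarge the list $k_1,\dots,k_P$ to include all critical points with $w=V$; this can only increase $W$. By simultaneous recurrence, there is a sequence $n\to\infty$ along which $b_n\to1$ in $C^1$ and $e^{in(k_i-E(k_i)/V)}\to1$ for every $i$. Take $t=n/V$.

The phase $Vk-E(k)$ is analytic on each closed band, and its first three derivatives never vanish together. By van der Corput's lemma, replacing $b_n$ by $1$ changes the integral by $o(t^{-1/3})$. The term containing $e^{-ink}$ is $O(1/t)$, and non-degenerate stationary points contribute $O(t^{-1/2})$. Each $k_i$ contributes
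$$
\frac{1+o(1)}{2\pi}\int_\R e^{it|w''(k_i)|u^3/6}\,du=(1+o(1))\Ai(0)\left(\frac{t|w''(k_i)|}2\right)^{-1/3}.
$$
These contributions are all asymptotically positive, so they add up.
\end{proof}

\noindent{\bf Proof of Theorem \ref{counter}.} Start with a configuration of order $1$ and apply Lemma \ref{split} repeatedly. We obtain matrices $J_m$, with spectra $\Sigma^{(m)}$ and weights at least $c(5/4)^m$. At stage $m$, Lemma \ref{airy} provides $n_m$ and $t_m>m$ such that
\begin{equation}\label{big}
t_m^{1/3}|(e^{-it_mJ_m}\delta_0,\delta_{n_m})|>c'(5/4)^m .
\end{equation}
Once the position $\pi\{\ell\alpha\}$ of a new slit is fixed, give its gap a new index $j$ so large that $2/j$ is less than its distance to all other gaps of that stage. Then take the height so small that $\gamma_j<\frac12\min\{e^{-j},\eta_\ell\}$.

Make all later changes so small that these strict inequalities, as well as \eqref{big}, survive in the limit. We also require that the heights converge to positive limits, that $J_m$ converges strongly to some $J$, and that $\sum_m|\Sigma^{(m+1)}\triangle\Sigma^{(m)}|<\infty$.

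By Carath\'eodory's convergence theorem, $\Sigma^{(m)}$ converges to the set $\Sigma$ of the limiting comb. This set satisfies \eqref{gaps} with $a=b=1$, and all its $\omega_j$ lie in $\Z\alpha+\Z$. By fact (3), $J$ is reflectionless on $\bigcap_{m\ge m_0}\Sigma^{(m)}$ for each $m_0$, and hence on $\Sigma$. Strong convergence gives $\sigma(J)\subset\Sigma$. The reverse inclusion holds because $J$ is reflectionless on the homogeneous set $\Sigma$.

Thus $(J,\sigma(J))$ is admissible. By fact (2), $p_n$ and $q_n$ are continuous functions of $n\alpha\in\T$. Finally, \eqref{big} shows that $t_m^{1/3}\|e^{-it_mJ}\|_{1\to\infty}\to\infty$.\qed

\section{Proof of Corollary \ref{xy}}
The Jordan--Wigner transformation produces fermionic operators $c_j$ with $\sigma_j^z=2c_j^*c_j-1$. After a change of signs of the $c_j$, the Hamiltonian $H_\Lambda$ becomes, up to a constant, the second quantization of the restriction of $T=-2H_{\eff}$ to $\Lambda$; see \cite{HSS}. These restrictions converge strongly to $T$. With $f_\beta(E)=(1+e^{\beta E})^{-1}$, Wick's rule gives
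$$
C_\beta(j,l;t)=4\,\bigl(f_\beta(T)e^{itT}\delta_j,\delta_l\bigr)\,\bigl((1-f_\beta(T))e^{-itT}\delta_l,\delta_j\bigr).
$$
The function $f_\beta$ is analytic near $\R$. By the Combes--Thomas estimate, $f_\beta(T)$ is bounded on $\ell^1$. Applying \eqref{upper} to both factors proves the bound. For $\beta=0$ we have $C_0(j,l;t)=|(e^{2itH_{\eff}}\delta_j,\delta_l)|^2$, so \eqref{lower} shows that the exponent is optimal.\qed

\end{document}
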